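\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\ta}{\theta}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\ha}{\widehat{a}}
\newcommand{\rk}{\operatorname{rk}}

\title{The Pieri matrix and the Nekrasov--Okounkov duality\\
for stable pairs over the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the symmetry in four line bundles predicted by Nekrasov and
Okounkov for the $K$-theoretic count of stable pairs on a local projective
line, in every degree. It is obtained from two evaluations of a trace of the
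Pieri matrix of Macdonald polynomials. In particular the $q$-difference
equations of the Hilbert scheme of points in the plane are self-dual under
three-dimensional mirror symmetry.
\end{abstract}

\section{Introduction}

In 2014, Nekrasov and Okounkov~\cite{NO} conjectured that the $K$-theoretic
Donaldson--Thomas theory of a threefold computes an index of membranes in a
Calabi--Yau fivefold, inside which the threefold is the fixed locus of a
one-parameter group. A given fivefold may carry several such groups. The
conjecture then predicts identities between curve counts on different
threefolds, and these make sense without any definition of membranes.

The basic example is the total space of four line bundles
$\cL_1,\ldots,\cL_4$ over $\mathsf{P}^1$ whose product is the canonical
bundle. Any two of them span a threefold, and its stable pairs of degree $n$
are counted by a Laurent series. The prediction is that all these series are
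expansions of one rational function, symmetric in the four bundles. This
symmetry mixes the variable of the series with the equivariant parameters,
so it cannot be seen coefficient by coefficient.

The problem also belongs to the theory of the Hilbert scheme of $n$ points
in the plane. The series are built from the ``vertex functions'' of this
variety, which solve a system of $q$-difference equations~\cite{Ok,OS}.
Exchanging $(\cL_1,\cL_2)$ with $(\cL_3,\cL_4)$ corresponds to its
conjectured self-duality under three-dimensional mirror
symmetry~\cite{AO}. In physics the remaining permutations reflect an
enhancement of supersymmetry, and the underlying dualities were tested on
sphere partition functions in~\cite{KWY}.

The case $n=1$ is treated in~\cite{NO}, and the resolved conifold is covered
by a product formula~\cite{KOO}. Mirror symmetry of vertex functions has
been proved for cotangent bundles of flag varieties~\cite{Di} and for bow
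varieties of finite type $A$~\cite{BD}, a class which does not contain the
Hilbert scheme. For the latter, Koroteev and Zeitlin~\cite{KZ} obtained
self-duality of the quantum $K$-theory ring, which corresponds to the limit
$q=1$. To our knowledge, for general $n$ and $q$ both the mirror symmetry
and the full symmetry have remained open.

We prove here the full symmetry, for every $n$, for arbitrary degrees of
the line bundles, and with all equivariant parameters.

As in the work of Lassalle and Schlosser~\cite{LS}, we
write the Pieri formula for Macdonald polynomials as an infinite matrix whose
entries are explicit $q$-products in free variables. We find that one of the
vertex functions is a weighted trace of this matrix. Conjugation by a
diagonal matrix leaves the trace unchanged, but brings out a new symmetry.
A second argument resembles
Krattenthaler's principle~\cite{Kr} that a matrix of solutions
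is inverted by solutions of the adjoint system, provided the eigenvalues
separate the indices. We apply this argument to vertex functions, and so pass from the
symmetry of one of them to that of the whole count. The explicit inverse
computed in~\cite{LS} is not needed.

Section~\ref{secinv} contains the inversion argument and involves no
geometry. Section~\ref{secpairs} defines the series, and
Section~\ref{secvert} shows that the argument applies to them. The trace is
computed in Section~\ref{sectrace}, and the duality is deduced in
Section~\ref{secmain}. Examples follow in Section~\ref{secspec}.

We do not treat curves of positive genus. Nor do we compute the matrix
relating vertex functions to their mirror images, which is expected to be
given by the elliptic stable envelopes of~\cite{AO}.

\section{Inversion of difference systems}\label{secinv}

\subsection{The adjoint system}

Let $t_1,t_2,t_3,t_4$ be indeterminates. Throughout we write
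\[q=t_1t_2t_3t_4,\qquad t=t_1t_2.\]
Put $K_0=\mathsf{Q}(t_1^{1/2},t_2^{1/2},q^{1/2})$. The field
$K=\mathsf{Q}(t_1^{1/2},\ldots,t_4^{1/2})$ is contained in
$\hK=K_0((t_3^{1/2}))$.

Let $L$ and $L'$ be the sets of vectors in $\mathsf{Z}^4$ with sum $0$ and
$-2$ respectively. The letter $e$ denotes an element of $L$, and $d$ an
element of $L'$. The substitutions $\tau^e:t_i\mapsto q^{e_i}t_i$ and
$\tau^d:t_i\mapsto q^{d_i}t_i$ act on $K$ and on $\hK$. We have
$\tau^eq=q$, $\tau^dq=1/q$ and
\[\tau^e\tau^{e'}=\tau^{e+e'},\qquad \tau^e\tau^d=\tau^{d+e},\qquad
\tau^d\tau^e=\tau^{d-e},\qquad \tau^d\tau^d=1.\]
The elements of $\hK$ fixed by all $\tau^e$ form the field
$\mathsf{Q}(q^{1/2})$, and are called constants.

Let $\Lambda$ be a set with $p$ elements. For each $\la\in\Lambda$ let
nonzero elements $V_\la\in\hK$ and $c_\la(e),E_\la(d)\in K$ be given, with
\begin{equation}\label{coc}
\begin{gathered}
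c_\la(e+e')=c_\la(e)\,\tau^ec_\la(e'),\\
\tau^dE_\la(d)=E_\la(d),\qquad c_\la(e)E_\la(d)=\tau^eE_\la(d-e).
\end{gathered}
\end{equation}
On $\hK^\Lambda$ define operators $S_e$ and sesquilinear forms by
\[(S_ef)_\la=c_\la(e)\,\tau^ef_\la,\qquad
\langle f,g\rangle_d=\sum_\la E_\la(d)\,f_\la\;\tau^dg_\la.\]
By \eqref{coc} we have $S_eS_{e'}=S_{e+e'}$,
$\tau^d\langle f,g\rangle_d=\langle g,f\rangle_d$ and
$\langle S_ef,g\rangle_d=\tau^e\langle f,g\rangle_{d-e}$. The last two
identities give
\begin{equation}\label{adj}
\langle S_ef,S_{e'}g\rangle_d=\tau^e\langle f,g\rangle_{d-e-e'}.
\end{equation}
Write $V=(V_\la)$ and $Z(d)=\langle V,V\rangle_d$. Let $M$ be the $K$-span
of the vectors $S_eV$. Let $I_\la$ be the set of difference equations
satisfied by $V_\la$, that is, of finitely supported families $(a_e)$ in $K$
with $\sum_e a_e\,c_\la(e)\,\tau^eV_\la=0$. We make three hypotheses:
\begin{enumerate}
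\item[(i)] for $\la\ne\mu$, no nonzero $f\in\hK$ satisfies
$c_\la(e)\,\tau^ef=c_\mu(e)f$ for all $e$;
\item[(ii)] every $Z(d)$ lies in $K$;
\item[(iii)] there is an index $o\in\Lambda$ with $I_\la\subset I_o$ for
all $\la$.
\end{enumerate}

\begin{Lemma}\label{leminv}
There are $e^1,\ldots,e^p\in L$ such that the matrix $\mathsf{V}$ with rows
$S_{e^i}V$ is invertible. For any $d$, its inverse is
\begin{equation}\label{inv}
\mathsf{V}^{-1}=\operatorname{diag}(E_\la(d))\;(\tau^d\mathsf{V})^{T}\;
\mathsf{G}^{-1},\qquad \mathsf{G}_{ij}=\tau^{e^i}Z(d-e^i-e^j).
\end{equation}
The rows of $\mathsf{V}$ form a basis of $M$ over $K$.
\end{Lemma}

\begin{proof}
By (i) the coordinate lines of $\hK^\Lambda$ are pairwise nonisomorphic
simple modules over the ring generated by $\hK$ and the $S_e$. Hence every
$\hK$-subspace stable under the $S_e$ is a coordinate subspace. As no $V_\la$
vanishes, the $S_eV$ span $\hK^\Lambda$, and $\mathsf{V}$ exists. By
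\eqref{adj} the Gram matrix of its rows is $\mathsf{G}$, which gives
\eqref{inv}. By \eqref{inv}, \eqref{adj} and (ii), each row vector
$(S_eV)\mathsf{V}^{-1}$ has entries in $K$.
\end{proof}

\begin{Lemma}\label{lemuniq}
The only $K$-subspaces of $M$ stable under the $S_e$ are $0$ and $M$. The
$I_\la$ are all equal to one set $I$, which consists of the families $(a_e)$
with
\begin{equation}\label{rel}
\sum_e a_e\,\tau^eZ(d-e)=0\qquad\text{for all }d.
\end{equation}
If a family $Z'(d)\in K$ satisfies \eqref{rel} for all $(a_e)\in I$, and
$\tau^dZ'(d)=Z'(d)$ for all $d$, then $Z'$ is a constant multiple of $Z$.
\end{Lemma}

\begin{proof}
Fix $d$. The form $\langle\,,\rangle_d$ is $K$-valued and nondegenerate on
$M$. A stable subspace $N\subset M$ spans a coordinate subspace $\hK^J$,
with $|J|=\dim N$. Its orthogonal in $M$ has dimension $p-|J|$, so it spans
$\hK^{\Lambda\setminus J}$. If $J$ and $\Lambda\setminus J$ were both
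nonempty, $M$ would contain a vector with nonzero coordinate at $o$ and zero
coordinate at some $\la$. This contradicts (iii).

In particular each coordinate is injective on $M$. So $(a_e)\in I_\la$ if
and only if $\sum a_eS_eV=0$. Pairing this vector with all the $S_{e'}V$
shows that the latter condition is equivalent to \eqref{rel}.

Now put $\langle S_eV,S_{e'}V\rangle'=\tau^eZ'(d-e-e')$. By the second
assumption on $Z'$, applying $\tau^d$ to this expression exchanges $e$ and
$e'$. By the first, it respects the linear relations among the $S_eV$. It
therefore defines a sesquilinear form on $M$, and
$\langle f,g\rangle'=\langle Cf,g\rangle_d$ for some $K$-linear map $C$.
Both forms satisfy $\langle S_ef,S_{-e}g\rangle=\tau^e\langle f,g\rangle$,
so $C$ commutes with the $S_e$. By (i) its extension to $\hK^\Lambda$ is
diagonal with constant entries. If $c$ is one of them, the kernel of $C-c$
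in $M$ is nonzero and stable. Hence $C=c$ and $Z'=cZ$.
\end{proof}

\subsection{A rationality criterion}

Hypothesis (ii) will follow from a variant of the Borel--Dwork
criterion~\cite{Dw}.

\begin{Lemma}\label{lemdw}
Let $f=\sum_{N\ge0}a_Nz^N$, where $a_N$ is a Laurent polynomial in $q^{1/2}$
over some field, involving only powers $q^r$ with $|r|\le C(N+1)$. If
$\sum_jp_j(z)f(q^jz)=0$ for some polynomials $p_j$, not all zero, then $f$
is rational.
\end{Lemma}

\begin{proof}
Say that $\sum b_Nz^N$ has slope $r$ if the order of $b_N$ at $q=0$ is at
least $rN-O(1)$. This property is preserved by multiplication by a
polynomial, and $f$ has slope $-C$. We may assume that the sum is over
$j\ge0$ and that $p_0\neq0$. If $Qf$ has slope $r$, the equation shows that
$p_0(z)\prod_{j\ge1}Q(q^jz)\,f(z)$ has slope $r+1$. So there is a polynomial
$Q$ with $Q(0)=1$ such that $Qf=\sum b_Nz^N$ has slope $C+1$.

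The determinant $\det_{0\le i,j\le N}(a_{i+j})$ is a Laurent polynomial of
degree at most $C(N+1)^2$ in $q$. Column operations replace $a_{i+j}$ by
$b_{i+j}$ for $j\ge\deg Q$, so its order at $q=0$ is at least
$(C+1)N^2-O(N)$. It therefore vanishes for all large $N$, and $f$ is
rational by Kronecker's theorem.
\end{proof}

\section{Stable pairs}\label{secpairs}

We refer to \cite{PT,NO,Ok} for the geometric facts recalled in this section.

\subsection{Weights}

Let $U=\sum_u m_uu$ be a finite integer combination of Laurent monomials.
Put $[u]=u^{-1/2}-u^{1/2}$ and
\[\overline U=\sum m_uu^{-1},\quad \rk U=\sum m_u,\quad
\det U=\prod u^{m_u},\quad \ha(U)=\prod_{u\ne1}[u]^{-m_u}.\]
If $U$ has no constant term, then $\ha(\overline U)=(-1)^{\rk U}\ha(U)$. To
a triple of such combinations we attach
\[W(U,U_3,U_4)=(-1)^{\rk U_4}\,\det(U_3-U_4)^{1/2}\;\ha(U).\]
The map $W$ turns sums into products, and commutes with $\tau^e$ and
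$\tau^d$. For a monomial $u$ we define the integer $e(u)$ by
$\tau^eu=q^{e(u)}u$.

\subsection{The partition function}

Fix $n\ge1$. For $d\in L'$ let $\cL_i$ be the line bundle of degree $d_i$ on
$\mathsf{P}^1$. A torus of rank four acts on $\bigoplus\cL_i$. We take the
fibre coordinates over $0$ to have weights $t_i$, and the local coordinate of
$\mathsf{P}^1$ to have weight $1/q$. The weights over $\infty$ are obtained
by applying $\tau^d$.

Let $\mathcal{M}_k$ be the moduli space of stable pairs
$\mathcal{O}\to\mathcal{F}$ on the total space of $\cL_1\oplus\cL_2$, of
degree $n$ over $\mathsf{P}^1$ and with $\chi(\mathcal{F})=k$. The direct
image $\cV$ of $\mathcal{F}$ on $\mathsf{P}^1$ is a vector bundle of rank
$n$. The virtual cotangent bundle of $\mathcal{M}_k$ is
\[\Omega=H^\bullet\big(\cV+\cV^*\cL_1\cL_2-(1-\cL_1)(1-\cL_2)\cV\cV^*\big)^*.\]
With $H_i=H^\bullet(\cV\cL_i)^*$, the partition function of~\cite{NO} is
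\begin{equation}\label{defZ}
Z(d)=\sum_k\chi\Big(\mathcal{M}_k,\;(-1)^{\rk H_4}\,\mathcal{O}^{\rm vir}
\otimes\det(\Omega+H_3-H_4)^{1/2}\Big),
\end{equation}
where $\chi$ is the equivariant Euler characteristic. The square root
exists on a finite cover of the torus. Indeed by Serre duality one may take
$\det H^\bullet(\cV+(\cL_1-1)\cV\cV^*)^{-1}\otimes(\det\cV|_0)^{-d_3}$
times a character. We have
\begin{equation}\label{ranks}
\rk\Omega=-n(d_3+d_4),\qquad \rk H_i=k+nd_i.
\end{equation}
The $k$-th term of \eqref{defZ} lies in $t_3^{\,k+n(d_3+d_4)/2}K_0$, and
$Z(d)\in\hK$.

\subsection{Vertex functions}

Let $\Lambda$ be the set of partitions of $n$. A reverse plane partition
$\pi$ of shape $\la$ is a filling of the diagram of $\la$ by nonnegative
integers $\pi_{ij}$, weakly increasing along rows and columns. We write
$|\pi|$ for their sum and put
\begin{gather*}
Y_\pi=\sum_{(i,j)\in\la}t_1^{j-1}t_2^{i-1}q^{\pi_{ij}},\qquad
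T(Y)=\overline Y+tY-(1-t_1)(1-t_2)Y\overline Y,\\
\bX_\pi=\frac1{1-q}\big(T(Y_\pi),\;t_3\overline Y_\pi,\;t_4\overline Y_\pi\big).
\end{gather*}
For the zero filling we write $Y_\la$ and $\bX_\la$. In terms of the arm
and leg lengths $a,l$ of the cells, one has the classical formula
\begin{equation}\label{hook}
T(Y_\la)=\sum_{\text{cells}}\big(t_1^{a+1}t_2^{-l}+t_1^{-a}t_2^{l+1}\big).
\end{equation}

The fixed points of the torus in $\bigsqcup\mathcal{M}_k$ are indexed by
pairs $(\pi,\pi')$ of the same shape $\la\in\Lambda$. At such a point
$(\Omega,H_3,H_4)=\bX_\pi+\tau^d\bX_{\pi'}$. Since $\pi$ is increasing, the
monomials of $T(Y_\pi)$ which are powers of $q$ have exponent $\le0$. Hence
$(T(Y_\pi)-T(Y_\la))/(1-q)$ has no constant term, and by \eqref{hook}
neither has $\Omega$. The virtual localization formula thus reads
\begin{equation}\label{loc}
Z(d)=\sum_{\la,\pi,\pi'}W(\bX_\pi+\tau^d\bX_{\pi'})
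=\sum_\la E_\la(d)\,V_\la\;\tau^dV_\la,
\end{equation}
where
\[V_\la=\sum_\pi W(\bX_\pi-\bX_\la),\qquad
E_\la(d)=W(\bX_\la+\tau^d\bX_\la).\]
With $c_\la(e)=W(\tau^e\bX_\la-\bX_\la)$, the identities \eqref{coc} are
immediate.

The $V_\la$ are the vertex functions of the Hilbert scheme. To make them
explicit, let $T^+(Y)=\overline Y+(t_1-1)Y\overline Y$, so that
$T=T^++t\overline{T^+}$. Put
\[U_\pi=\frac{T^+(Y_\pi)-T^+(Y_\la)}{1-q}=\sum_um_uu.\]
As above, $U_\pi$ has no constant term. The first component of
$\bX_\pi-\bX_\la$ is $U_\pi-\overline{qU_\pi/t}$. The other two components
have rank $|\pi|$, and so has $U_\pi$. Therefore
\begin{equation}\label{vert}
W(\bX_\pi-\bX_\la)=t_4^{-|\pi|}\prod_u\Big(\frac{1-qu/t}{1-u}\Big)^{m_u}.
\end{equation}
We use the notation $(u)_\infty=\prod_{j\ge0}(1-uq^j)$ and
$(u)_k=(u)_\infty/(uq^k)_\infty$. A term $\pm vq^k$ of $T^+(Y_\pi)$, with
$v$ a monomial in $t_1,t_2$, contributes $((v)_k/(qv/t)_k)^{\pm1}$ to
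\eqref{vert}.

\section{The difference system of vertex functions}\label{secvert}

We now verify the three hypotheses of Section~\ref{secinv}.

\begin{Lemma}\label{lemsep}
Hypothesis {\rm(i)} holds.
\end{Lemma}

\begin{proof}
Suppose $c_\la(e)\tau^ef=c_\mu(e)f$ with $f\ne0$. Each $c_\la(e)$ is a power
of $t_3^{1/2}$ times an element of $K_0$. So we may replace $f$ by its lowest
term, and assume $f\in K$. Dividing by a power of $q^{1/2}-1$, we may also
assume that $f$ is finite and nonzero at $q^{1/2}=1$. There
$\tau^ef/f=1$.

Write $D=T(Y_\la)-T(Y_\mu)=\sum m_uu$. At $q^{1/2}=1$ the ratio
$c_\la(e)/c_\mu(e)$ is a signed monomial times $\prod_u[u]^{m_ue(u)}$. The
elements $[u]$, with $u\neq1$ taken up to inversion, are multiplicatively
independent modulo signed monomials, as their cyclotomic factors show. Hence
$(m_u-m_{1/u})e(u)=0$ for all $e$, that is $D=\overline D$. Since also
$D=t\overline D$, we get $D=0$. By \eqref{hook}, $\la$ and $\mu$ have the
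same multiset of arm lengths, so they are equal.
\end{proof}

Closely related rationality statements are proved in \cite{OS,Sm}. We give a
direct argument for the one we need.

\begin{Lemma}\label{lemrat}
Hypothesis {\rm(ii)} holds.
\end{Lemma}

\begin{proof}
The characteristic polynomials of the two maps $\cV\to\cV\cL_i$ define an
equivariant morphism
\[\mathcal{M}_k\to\mathcal{A}=\bigoplus_{j=1}^n
\big(H^0(\cL_1^j)\oplus H^0(\cL_2^j)\big).\]
It is proper. Indeed these polynomials annihilate $\mathcal{F}$, and so
confine its support to a scheme finite over $\mathsf{P}^1\times\mathcal{A}$,
while stable pairs on a projective compactification have projective moduli.
Let $\delta=\prod(1-u)$, over the weights $u$ of the coordinates of
$\mathcal{A}$. It is nonzero and independent of $k$. By properness, every
coefficient of the series $\delta Z(d)$ is a Laurent polynomial.

In \eqref{vert} there are $O(|\pi|)$ factors. As functions of $q$, with
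$t_1,t_2,t_3$ fixed, they have order between $-1$ and $1$ at $q=0$ and at
$q=\infty$. By \eqref{loc}, the powers of $q$ in the $N$-th coefficient of
$\delta Z(d)$ are therefore bounded linearly in $N$.

Finally $V_\la$ is a sum, over the lattice points of a rational cone, of
ratios of $q$-shifted factorials with linear indices. Each power of $t_3$
receives finitely many terms. Such a sum satisfies a nontrivial linear
$q$-difference equation in $t_3$~\cite{WZ,GL}. This property is preserved by
$\tau^d$, by sums and by products. So Lemma~\ref{lemdw} applies to
$\delta Z(d)$, after removal of a power of $t_3$.
\end{proof}

The next proof compares residues at two fixed points joined by an invariant
curve, in the manner of Givental~\cite{Gi}.

\begin{Lemma}\label{lemres}
Hypothesis {\rm(iii)} holds, with $o$ the one row partition $(n)$.
\end{Lemma}

\begin{proof}
Let $\la$ have $l\ge2$ parts, and let
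$\mu=(\la_1+\la_l,\la_2,\ldots,\la_{l-1})$. By induction on $l$ it is enough
to show that $I_\la\subset I_\mu$. Take $(a_e)\in I_\la$, so that
\begin{equation}\label{res0}
\sum_{e,\pi}a_e\,W(\tau^e\bX_\pi-\bX_\la)=0.
\end{equation}
We may assume that the $a_e$ are Laurent polynomials.

Put $w=t_1^{\la_1}t_2^{1-l}$. Multiplication by $w$ moves the last row of
$\la$ to the end of the first row. Let $m$ be a large prime and
$m_e=m+e(w)$. We shall specialize $w^{1/2}=q^{m/2}$. Monomials then still
form a free abelian group, and we write $W'$ for the map $W$ computed in this
group.

All exponents of $t_1$ in $T(Y_\pi)$ lie between $1-\la_1$ and $\la_1$.
Looking also at the exponent of $t_2$, we see that $T(Y_\pi)$ has exactly one
term of the form $w^jq^r$ with $j\ne0$. This term is
$wq^{\pi_{1,\la_1}-\pi_{l,1}}$, and it comes from $t_1Y\overline Y$. It
follows that the first component of $\tau^e\bX_\pi-\bX_\la$ contains a
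nontrivial power of $wq^{-m}$ if and only if
\begin{equation}\label{sing}
\pi_{l,1}\ge\pi_{1,\la_1}+m_e.
\end{equation}
In that case it contains only $wq^{-m}$ itself, with coefficient $1$.

Given $\pi$ satisfying \eqref{sing}, subtract $m_e$ from the entries of its
last row and move that row to the end of the first. This gives a reverse
plane partition $\rho$ of shape $\mu$, and
$\tau^e\bX_\pi=\tau^e\bX_\rho$ after specialization. The map
$\pi\mapsto\rho$ is injective, and its image contains every $\rho$ with
$|\rho|\le m_e$.

Multiply \eqref{res0} by $[wq^{-m}]$, specialize each coefficient, and divide
by $W'(\bX_\mu-\bX_\la)$, which is nonzero. We obtain
\[\sum_{e,\rho}a_e\,W'(\tau^e\bX_\rho-\bX_\mu)=0,\]
with $\rho$ running over this image. Now fix a power of $t_3$. Only finitely
many pairs $(e,\rho)$ can contribute to it, independently of $m$. For large
$m$ all of them occur in the sum, and for all of them $W'$ is the
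specialization of $W$. So the coefficient of this power in
$\sum_ea_ec_\mu(e)\tau^eV_\mu$ vanishes on infinitely many distinct
hypersurfaces. Being rational, it is zero.
\end{proof}

\section{Trace of the Pieri matrix}\label{sectrace}

\subsection{Macdonald polynomials}

Here $0<q,t<1$, and we use the notation of \cite[Ch.~VI]{Ma} in $n$ variables
$x=(x_1,\ldots,x_n)$. The polynomials $P_\nu$ are extended to weakly
decreasing $\nu\in\mathsf{Z}^n$ by $P_{\nu+1^n}=x_1\cdots x_nP_\nu$. Let
$\xi_\nu$ be the point with coordinates $q^{\nu_i}t^{n-i}$, and put
\begin{gather*}
p_\nu=\frac{P_\nu}{P_\nu(\xi_0)},\qquad
f(u)=\frac{(tu)_\infty}{(qu)_\infty},\qquad
\Delta(x)=\prod_{i<j}(x_i-x_j),\\
\gamma(x)=\exp\Big(\sum_i\frac{(\log x_i)^2}{2\log q}\Big).
\end{gather*}
We shall use the symmetry $p_\mu(\xi_\nu)=p_\nu(\xi_\mu)$ and the Cauchy
formula \cite[VI, (6.6) and (4.13)]{Ma}
\begin{equation}\label{cauchy}
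\sum_\nu P_\nu(x)Q_\nu(y)=\prod_{i,j}\frac{(tx_iy_j)_\infty}{(x_iy_j)_\infty},
\end{equation}
where the sum is over partitions. With the Haar measure of the unit torus,
let
\[(F,G)=\frac1{n!}\int F(x)\,G(x^{-1})\,
\frac{\Delta(x)\Delta(x^{-1})}{\prod_{i,j}f(x_i/x_j)}.\]
Then by \cite[VI, (9.5) and \S9, Ex.~1]{Ma},
\begin{equation}\label{norm}
(P_\mu,Q_\nu)=\delta_{\mu\nu}\prod_{i=1}^nf(q^{\nu_i}t^{n-i})^{-1}.
\end{equation}

The Pieri formula is $g_rP_\nu=\sum_\mu\varphi_{\mu/\nu}P_\mu$, where
$g_r=Q_{(r)}$ and $\mu-\nu$ runs over horizontal $r$-strips. As in~\cite{LS}
we use its analytic form. For $\mu$ of length $n$ this is
\cite[VI, \S6, Ex.~2]{Ma}
\begin{equation}\label{pieri}
\varphi_{\mu/\nu}=\prod_{1\le i\le j\le n}
\frac{f(q^{\mu_i-\mu_j}t^{j-i})}{f(q^{\mu_i-\nu_j}t^{j-i})}
\prod_{1\le i<j\le n}
\frac{f(q^{\nu_i-\nu_j}t^{j-i-1})}{f(q^{\nu_i-\mu_j}t^{j-i-1})}.
\end{equation}
Its dual is the difference equation of Noumi and Sano~\cite{NS},
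\begin{equation}\label{ns}
\begin{gathered}
\sum_{\ta\in\mathsf{N}^n,\,|\ta|=r}C_\ta(x)\,P_\nu(q^\ta x)=g_r(\xi_\nu)P_\nu(x),\\
C_\ta(x)=\frac{\Delta(q^\ta x)}{\Delta(x)}
\prod_{i,j}\frac{(tx_i/x_j)_{\ta_i}}{(qx_i/x_j)_{\ta_i}}.
\end{gathered}
\end{equation}
Finally, the Cherednik--Macdonald--Mehta identity \cite{Ch,EK} provides a
linear form $\Phi$ on symmetric Laurent polynomials such that
\begin{equation}\label{cmm}
\Phi(p_\mu p_\nu)=\gamma(\xi_\mu)\,\gamma(\xi_\nu)\,p_\nu(\xi_\mu).
\end{equation}

Fix an integer $\sigma\ge1$ and let $h=(x_1\cdots x_n)^{-\sigma}g_{n\sigma}$.
Let $\nabla$ be the diagonal operator $P_\nu\mapsto\gamma(\xi_\nu)P_\nu$. The
following lemma is an instance of Cherednik's braid relation between
Gaussians.

\begin{Lemma}\label{lemconj}
For any symmetric Laurent polynomial $F$ we have
\[(\nabla h\nabla^{-1}F)(x)=t^{-\sigma\binom n2}\sum_m
q^{\sum_im_i^2/2}\,x^m\,C_{m+\sigma^n}(x)\,F(q^mx),\]
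the sum being over $m\in\mathsf{Z}^n$ with $|m|=0$ and all $m_i\ge-\sigma$.
\end{Lemma}

\begin{proof}
Take $\mu$ with all $\mu_i-\mu_{i+1}$ large. Evaluating \eqref{ns} at
$x=\xi_\mu$ and using the symmetry, we find that
\[h\,p_\mu=t^{-\sigma\binom n2}\sum_mC_{m+\sigma^n}(\xi_\mu)\,p_{\mu+m}\]
holds at every point $\xi_\nu$, hence identically. Multiply by
$\nabla^{-1}F$ and apply $\Phi$. By \eqref{cmm} we have
$\Phi(p_\mu G)=\gamma(\xi_\mu)(\nabla G)(\xi_\mu)$ for all $G$. Since
$\gamma(q^mx)/\gamma(x)=q^{\sum m_i^2/2}x^m$, this gives the statement at
$x=\xi_\mu$. These points are Zariski dense.
\end{proof}

\subsection{The one row vertex function}

Put $A=q/t_2$ and $B=q/t_4$, so that $AB=qt_1t_3$ and $t=B/t_3$. Define
\[R=\Gamma\,V_{(n)},\qquad
\Gamma=\prod_{j=1}^n\frac{(At_1^{j-1})_\infty}{(t_1^j)_\infty}.\]
For $0=\pi_0\le\pi_1\le\cdots\le\pi_n$ write $k_i=\pi_i-\pi_{i-1}$ and
$y_i=t_1^{i-1}q^{\pi_i}$. Then
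\[T^+(Y_\pi)=\sum_j\frac{t_1y_n}{y_j}+\sum_{i,j}(q^{-k_i}-1)\frac{y_i}{y_j}.\]
We insert this in \eqref{vert} and reverse the finite products with $i\le j$.
The reversal produces the factor $(q/t)^{|\pi|}$, because
$\sum_{i\le j}k_i=|\pi|$. The result is
\begin{equation}\label{row}
R=\sum_\pi t_3^{|\pi|}\prod_j\frac{(Ay_n/y_j)_\infty}{(t_1y_n/y_j)_\infty}
\prod_{j<i}\frac{(Ay_{i-1}/y_j)_{k_i}}{(t_1y_{i-1}/y_j)_{k_i}}
\prod_{i\le j}\frac{(By_j/t_3y_i)_{k_i}}{(qy_j/y_i)_{k_i}}.
\end{equation}
Fix $0<q<1$. If $t_1,t_3,A,B$ have modulus at most $\varepsilon<1/2$, each
term is holomorphic in these four variables, and is bounded by a constant
times $(2\varepsilon)^{|\pi|}$. So $R$ is the restriction to the quadric
$AB=qt_1t_3$ of a function holomorphic near the origin.

\begin{Theorem}\label{throw}
The function $R$ is unchanged when $t_1$ and $t_3$ are exchanged, $t_2$ and
$t_4$ being fixed.
\end{Theorem}

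\begin{Remark}
The use of a Gaussian in the proof is modelled on the comparison of matrix
integrals in~\cite{KWY}.
\end{Remark}

\begin{proof}
First let $t_2=q^{-\sigma}$, with $t_1,t_3>0$ small. Then $0<t<1$. Consider
the weighted trace
\[\Theta=\sum_\nu t_3^{|\nu|}\,(hP_\nu,Q_\nu)
=\sum_\nu t_3^{|\nu|}\,\varphi_{(\nu+\sigma^n)/\nu}
\prod_if(q^{\nu_i}t^{n-i})^{-1},\]
over partitions of length at most $n$. Only those with
$\nu_i-\nu_{i+1}\ge\sigma$ for $i<n$ give horizontal strips. They can be
written $\nu_{n+1-i}=(i-1)\sigma+\pi_i$, and then
$\xi_\nu=(y_n,\ldots,y_1)$. By \eqref{pieri},
\[\Theta=t_3^{\sigma\binom n2}\sum_\pi t_3^{|\pi|}\prod_j\frac1{f(y_j)}
\prod_{i\le j}\frac{f(y_j/y_i)}{f(y_j/t_2y_i)}
\prod_{i<j}\frac{f(y_j/ty_i)}{f(y_j/t_1y_i)}.\]
This sum agrees term by term with \eqref{row}. To see it, use
$(Au)_\infty/(t_1u)_\infty=1/f(u/t_2)$ and $(tu)_k/(qu)_k=f(u)/f(q^ku)$,
together with $y_1=q^{k_1}$ and $y_i=t_1q^{k_i}y_{i-1}$. Thus
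$\Theta=t_3^{\sigma\binom n2}R$.

On the other hand $h$ and $\nabla h\nabla^{-1}$ have the same diagonal
entries in the basis $P_\nu$. We may therefore replace $h$ in $\Theta$ by the
operator of Lemma~\ref{lemconj}. For $\ta=m+\sigma^n$ and
$w_{ij}=q^{m_i}x_i/x_j$ we have
\[\frac{C_\ta(x)\,\Delta(x)}{\prod_{i,j}f(x_i/x_j)}
=q^{\sigma\binom n2}\,\Delta(q^mx)
\prod_{i,j}\frac{(Aw_{ij})_\infty}{(t_1w_{ij})_\infty},\]
which is continuous on the unit torus. We sum over $\nu$ under the integral
by \eqref{cauchy}, the convergence being uniform for small $t_3$. Since
$tt_3=B=q/t_4$, we obtain
\begin{equation}\label{sym}
R=\frac{t_4^{\sigma\binom n2}}{n!}\sum_mq^{\sum_im_i^2/2}
\int x^m\,\Delta(q^mx)\,\Delta(x^{-1})
\prod_{i,j}\frac{(Aw_{ij})_\infty\,(Bw_{ij})_\infty}
{(t_1w_{ij})_\infty\,(t_3w_{ij})_\infty}.
\end{equation}
The sum is finite, and each term is symmetric in $t_1$ and $t_3$.

For general $t_2$, substitute $B=qt_1t_3/A$ in the Taylor series of
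\eqref{row}. The coefficient $r_{ab}(A)$ of $t_1^at_3^b$ is meromorphic at
$A=0$. By \eqref{sym}, $r_{ab}-r_{ba}$ vanishes at $A=q^{1+\sigma}$ for all
large $\sigma$. Hence it vanishes identically.
\end{proof}

A permutation $s\in S_4$ acts on $K$ by $st_i=t_{s(i)}$, and on
$\mathsf{Z}^4$ by $(se)_{s(i)}=e_i$. Then $s\tau^es^{-1}=\tau^{se}$, and
likewise for $\tau^d$. It acts on families by $(sa)_{se}=s(a_e)$ and
$(sZ)(sd)=s(Z(d))$.

\begin{Corollary}\label{corrow}
The set $I_{(n)}$ is stable under the transposition $(13)$.
\end{Corollary}

\begin{proof}
Write $\partial=(\tau^e-1)/(1-q)$ and $Y=Y_{(n)}$. Then
$T^+=T^+(Y)=\sum_{j=1}^nt_1^j$, and
$\partial T(Y)=\partial T^+-\overline{\partial(t_3t_4T^+)}$. It follows that
$c_{(n)}(e)=\kappa(e)\,\tau^e\Gamma/\Gamma$, where
\[\kappa(e)=(-1)^{\rk\partial(t_3t_4T^++t_4\overline Y)}
\Big(\det\partial\big((1-t_3t_4)T^++(t_3-t_4)\overline Y\big)\Big)^{1/2}.\]
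For a monomial $u$ with $e(u)=k$ we have $\rk\partial u=-k$ and
$\det\partial u=u^{-k}q^{-\binom k2}$. Substituting, we find
\[\kappa(e)=(-1)^{n(e_1+e_3)}\,
\big(t_1^{e_3}t_3^{e_1}q^{e_1e_3}\big)^{\binom n2}\,
\big(\det\partial(t_1+t_3-q/t_2-t_4)\big)^{n/2}.\]
This is invariant under the exchange of $(t_1,e_1)$ and $(t_3,e_3)$.

Now $(a_e)\in I_{(n)}$ if and only if $\sum_ea_e\,\kappa(e)\,\tau^eR=0$.
Since the series converge, this formal identity is equivalent to the same
identity between functions, for $0<q<1$ and small positive $t_1,t_3,A,B$.
That domain is stable under $(13)$, so Theorem~\ref{throw} gives the claim.
\end{proof}

\section{Main result}\label{secmain}

The duality predicted in~\cite{NO} now follows.

\begin{Theorem}\label{thmain}
Let $n\ge1$ and let $d_1,\ldots,d_4$ be integers with sum $-2$. The series
\eqref{defZ} is the expansion of a rational function of
$t_1^{1/2},\ldots,t_4^{1/2}$. This function is unchanged by every permutation
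of the four pairs $(t_i,d_i)$.
\end{Theorem}

\begin{proof}
Rationality is Lemma~\ref{lemrat}. We must show that $sZ=Z$ for all
$s\in S_4$. For $s=(12)$ this follows from \eqref{loc} by transposing all
diagrams.

Let $s=(13)$. By Section~\ref{secvert}, Lemma~\ref{lemuniq} applies, and by
Corollary~\ref{corrow} we have $sI=I$. So the family $sZ$ satisfies both
conditions of that lemma, and is a constant multiple of $Z$. Note that
$Z\neq0$ by Lemma~\ref{leminv}. The group generated by $(12)$ and $(13)$
therefore acts by a character on the line of constant multiples of $Z$. These
two transpositions are conjugate, whence $(13)Z=Z$.

Finally let $\omega$ be the substitution
\[(t_1,t_2,t_3,t_4)\mapsto(1/t_1,1/t_2,1/t_4,1/t_3),\]
combined with the exchange of $d_3$ and $d_4$. It preserves $K_0$ and sends
$t_3$ to $tt_3/q$, so it may be applied to \eqref{loc} term by term. It
replaces $(\Omega,H_3,H_4)$ by
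$(\overline\Omega,\overline H_4,\overline H_3)$. This multiplies $W$ by
$(-1)^{\rk\Omega+\rk H_3-\rk H_4}$, which is $1$ by \eqref{ranks}. Thus $Z$
is invariant under $\omega$, and so under $\omega\,(13)\,\omega=(14)$. The
transpositions $(12)$, $(13)$, $(14)$ generate $S_4$.
\end{proof}

In terms of the Hilbert scheme we obtain the following statement.

\begin{Theorem}\label{thmirror}
The vertex functions $V_\la$ of the Hilbert scheme of $n$ points in the
plane, with the multipliers $c_\la(e)$, all satisfy the same system $I$ of
$q$-difference equations. This system is irreducible, its rank is the number
of partitions of $n$, and it is invariant under $S_4$.
\end{Theorem}

\begin{proof}
Everything except the invariance is contained in Lemmas~\ref{leminv}
and~\ref{lemuniq}. The invariance follows from Theorem~\ref{thmain}, since
\eqref{rel} describes $I$ in terms of $Z$ alone.
\end{proof}

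\begin{Remark}
The permutation $(13)(24)$ exchanges the K\"ahler variable $t_3$ with the
equivariant variable $t_1$, and replaces the weight $t$ of the symplectic
form by $q/t$. For this permutation Theorem~\ref{thmirror} is the mirror
self-duality of the difference equations. It includes the equations which
shift $t$.
\end{Remark}

\section{Some special cases}\label{secspec}

For $n=1$ the $q$-binomial theorem gives
$R=(A)_\infty(B)_\infty/\big((t_1)_\infty(t_3)_\infty\big)$, and \eqref{loc}
becomes
\[Z(d)=\prod_{i=1}^4\ha\Big(t_i\,\frac{1-q^{d_i+1}}{1-q}\Big).\]
This is the contribution of a single membrane in~\cite{NO}.

For $n=2$ and $d=(0,-1,0,-1)$, a direct computation from \eqref{loc} gives
\[Z(d)=\frac{t_1t_3}{(1-t_1)(1-t_1^2)}+\frac{t_1t_3^2}{(1-t_1)^2}+\cdots.\]
Three fixed points contribute to the second term, and their poles at
$t_2=t_1$ and $t_2=qt_1$ cancel. These two terms begin the expansion of
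\[\frac{t_1t_3\,(1+t_1t_3)}{(1-t_1)(1-t_1^2)(1-t_3)(1-t_3^2)}.\]
With $t_2$ in place of $t_3$, this function is the lowest term
$\sum_\la\ha(T(Y_\la))$ of the series for $d=(0,0,-1,-1)$.

For general $n$, Theorem~\ref{throw} extends by continuity to the points of
the quadric where $A=0$. At $A=t_1=0$ the sum \eqref{row} is a product of $n$
binomial series. Comparing with $A=t_3=0$ we obtain the summation
\[\sum_\pi\prod_j\frac1{(t_1y_n/y_j)_\infty}
\prod_{j<i}\frac1{(t_1y_{i-1}/y_j)_{k_i}}
\prod_{i\le j}\frac{(-By_j/y_i)^{k_i}\,q^{\binom{k_i}2}}{(qy_j/y_i)_{k_i}}
=\prod_{j=1}^n\frac{(Bt_1^{j-1})_\infty}{(t_1^j)_\infty}.\]

\end{document}
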